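# Long-Time Behavior of the Sobolev Gradient Flows of the Möbius Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reiter and Schumacher constructed two Sobolev gradient flows for the Möbius energy, a free one and one that preserves arc length, and proved that they exist for short times. We show that both exist for all positive and negative times, in the entire range of admissible Sobolev exponents. The free flow converges to a smooth critical knot unless at least two non-circular critical knots separate from each other in infinite time. This exception does occur: we prove that mirror-symmetric critical knots are round circles, so that a symmetric square knot pulls tight.

**MSC-2020 classification:** 49Q10; 53A04; 57K10; 58D10

## 1 Introduction

O'Hara's Möbius energy [O] assigns to a closed embedded curve $\gamma\colon\mathbb T\to\mathbb R^m$, where $\mathbb T=\mathbb R/\mathbb Z$ and $m\ge2$, the number
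$$\mathcal E(\gamma)=\int_{\mathbb T}\int_{\mathbb T}E\;\omega(x)\,\omega(y),\qquad E=\frac1{|\gamma(x)-\gamma(y)|^2}-\frac1{\varrho_\gamma(x,y)^2}.$$
Here $\omega=|\gamma'|\,dx$, and $\varrho_\gamma$ is the distance along the curve. Self-intersections cost infinite energy, so one hopes that a gradient flow carries each knot to a critical shape of the same type. The obstacle is scale invariance: a knotted arc can shrink to a point at bounded cost. We show that this never happens in finite time along the Sobolev gradient flows of [RS], and that it can happen in infinite time.

### Previous work

Freedman, He, and Wang [FHW] found minimizers in prime knot classes. On the basis of experiments, Kusner and Sullivan [KS] conjectured that composite classes contain none. Critical points are smooth [BRS1], and rotationally symmetric ones were constructed in [BGRM]. The $L^2$-gradient flow, first studied by He [H], is known to exist globally and to converge near local minimizers [B1] and for planar curves [B2].

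For Sobolev gradient flows of other knot energies, long-time existence was obtained in [KSSM, MSM], subconvergence in [FSSM], and convergence in [DF]. In these results a bound on the energy controls the curve in a space that embeds compactly into $C^1$. The Möbius energy lacks this property, and [FSSM] covers it only after the bending energy has been added. For the Möbius energy alone, the best result that we know is the short-time existence in [RS], where long-time existence is left open.

### Sobolev gradients

Fix $\frac12<\sigma<1$ and $2\le p<\infty$. This is the full range of [RS], whose parameter is $\nu=\sigma-\frac12$. Let $\mathcal C$ be the open set of immersed embeddings in $\mathcal X=W^{1+\sigma,p}(\mathbb T;\mathbb R^m)$. Let $\mathcal M\subset\mathcal C$ be the submanifold of curves with a given constant speed and barycenter $0$. With $\mathcal Du=u'/|\gamma'|$, its tangent space consists of the $u\in\mathcal X$ with $\mathcal D\gamma\cdot\mathcal Du=0$ and $\int u\,\omega=0$. The metric of [RS] is
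$$G_\gamma(u,u)=\iint\frac{|\mathcal Du(x)-\mathcal Du(y)|^2+E\,|u(x)-u(y)|^2}{|\gamma(x)-\gamma(y)|^2}\,\omega(x)\,\omega(y)+\Big|\int u\,\omega\Big|^2 .$$
We build on the following result.

**Theorem** ([RS, Theorems 1.1 and 1.2]). *On each of the manifolds $\mathcal C$ and $\mathcal M$ there is a unique vector field $\operatorname{grad}\mathcal E$ with $G_\gamma(\operatorname{grad}\mathcal E,w)=D\mathcal E(\gamma)\,w$ for all tangent vectors $w$. It is locally Lipschitz continuous in the norm of $\mathcal X$.*

We call $\partial_t\gamma_t=-\operatorname{grad}\mathcal E|_{\gamma_t}$ the *free flow* on $\mathcal C$ and the *projected flow* on $\mathcal M$.

### All the way down

The *normalization* $\hat\gamma$ of $\gamma$ is obtained by scaling $\gamma-\gamma(0)$ to length one and parametrizing it by arc length, starting at $0$.

**Theorem 1.1 (Global existence).** *Every trajectory of the free flow and of the projected flow exists for all $t\in\mathbb R$. Moreover, $\|\hat\gamma_t\|_{\mathcal X}\le Ce^{C\sqrt t}$ for $t\ge0$, with $C$ depending on $\gamma_0$.*

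A *critical knot* is a smooth embedding with $D\mathcal E=0$. We say that a trajectory *converges* if, as $t\to\infty$, the curves $\gamma_t$ converge uniformly, their lengths have a positive limit, and the $\hat\gamma_t$ stay bounded in $\mathcal X$ and tend uniformly to a critical knot. The last convergence then holds in $C^1$ and in $W^{3/2,2}$, so the limit is isotopic to $\gamma_0$. Put $\mathcal E_\infty=\lim_{t\to\infty}\mathcal E(\gamma_t)$.

**Theorem 1.2 (Convergence or splitting).**

(a) *If a trajectory of the free flow does not converge, then there are two non-circular critical knots $\eta_1,\eta_2$ with*
$$\mathcal E(\eta_1)+\mathcal E(\eta_2)-4\le\mathcal E_\infty .$$
*For $m=3$, the knot $\eta_1\#\eta_2$ is a connected summand of $\gamma_0$.*

(b) *If a trajectory of the projected flow does not converge, then there is a non-circular critical knot $\eta$ with $\mathcal E(\eta)\le\mathcal E_\infty$. For $m=3$, it is a connected summand of $\gamma_0$.*

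These knots arise as limits of Möbius images of $\gamma_{t_k}$ with $t_k\to\infty$. Let $\mathcal E_*$ be the infimum of the energies of the non-circular critical knots in $\mathbb R^m$.

**Corollary 1.3.**

1. *Under both flows, every planar curve converges to a round circle.*
2. *We have $\mathcal E_*>4$. The free flow converges if $\mathcal E(\gamma_0)\le2\mathcal E_*-4$, and the projected flow converges if $\mathcal E(\gamma_0)\le\mathcal E_*$.*
3. *Let $m=3$. Each of the two flows takes all unknots to round circles if and only if all critical unknots are round. In that case the free flow also converges for every prime knot.*

In view of [DF] one might expect every trajectory to converge. This is false. Call a curve in $\mathbb R^3$ *mirror-symmetric* if $\gamma(-x)=\mathsf R\gamma(x)$, where $\mathsf R$ is the reflection in the plane $e_3^\perp$. The connected sum of any knot with its reversed mirror image, for instance the square knot, has such representatives.

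**Theorem 1.4 (Pull-tight).** *Every mirror-symmetric critical knot is a round circle. If $\gamma_0$ is mirror-symmetric and nontrivially knotted, then $\|\hat\gamma_t\|_{\mathcal X}\to\infty$ as $t\to\infty$ under both flows. Under the free flow, the uniform distance from the knotted curves $\hat\gamma_t$ to the set of round circles tends to zero.*

The proofs rest on the observation that the flows damp the high frequencies of the unit tangent at rate $\frac13$. We combine it with the logarithmic inequality of Brezis and Gallouet [BG] and with a blow-up analysis in the spirit of [St, B2]. For convergence we prove a Łojasiewicz–Simon inequality (cf. [Si, OS, DF]) in the energy space. Its proof treats $\mathcal E$ as a functional of the unit tangent, as in [BRS2], and uses antisymmetric test fields and three-term commutators, as in [Sh, DR, BRS1]. Theorem 1.4 comes from a balance of forces and reflection positivity; for the latter compare [FL].

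### Future directions

We do not prove an energy identity in Theorem 1.2, convergence in the norm of $\mathcal X$ itself, or statement (a) for the projected flow. Nor do we decide whether non-round critical unknots exist. Theorem 1.4 confirms the prediction of Kusner and Sullivan only within the class of mirror-symmetric curves.

## 2 Preliminaries

### General notation

Unless stated otherwise, constants $C$ depend only on $m$, $\sigma$, $p$, and an upper bound for the energy. The symbol $\iint$ denotes integration over $x\in\mathbb T$ and $|z|<\frac12$, and $y=x+z$. We put
$$\Delta f=f(y)-f(x),\quad \bar f=\int_0^1f(x+\vartheta z)\,d\vartheta,\quad \{f,g\}=\overline{f\cdot g}-\bar f\cdot\bar g,\quad o_f=\{f,f\}^{1/2}.$$
Thus $o_f$ is the mean square oscillation of $f$ on the arc from $x$ to $y$, and $\|f\|_*=\sup o_f$ is the BMO seminorm. Further, let
$$B(f,g)=\iint\frac{\Delta f\cdot\Delta g}{z^2},\qquad Q(f,g)=2\iint\frac{\{f,g\}}{z^2},\qquad Sf(x)=\Big(\int\frac{|\Delta f|^2}{z^2}\,dz\Big)^{1/2}.$$
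Let $\Lambda$ be the Fourier multiplier $2\pi|k|^{1/2}$. The theorems of Fubini and Parseval give
$$Q(f,g)=\iint\Delta f\cdot\Delta g\,\Big(\frac1{3z^2}-4+\frac{16}3|z|\Big),\qquad \int\Lambda f\cdot\Lambda g=\iint\frac{\pi^2\,\Delta f\cdot\Delta g}{\sin^2(\pi z)}.\tag{2.1}$$
So $B$, $3Q$, and $\int\Lambda f\cdot\Lambda g$ differ only by bounded kernels. For $\vartheta\in[0,1]$ we have $o_f^2\le\int_0^1|f(x+\vartheta'z)-f(x+\vartheta z)|^2d\vartheta'$, and a substitution yields
$$\iint z^{-2}o_f^2\,|\phi(x+\vartheta z)|\le\int(Sf)^2|\phi|.\tag{2.2}$$
For a unit vector field $\tau$ and a scalar function $b$,
$$\Delta\tau\cdot\Delta(b\tau)=\tfrac12\big(b(x)+b(y)\big)|\Delta\tau|^2,\qquad\text{so}\qquad B(\tau,b\tau)=\int b\,(S\tau)^2.\tag{2.3}$$

### Spaces

We write $\|\cdot\|_q$ for Lebesgue norms, $H^s=W^{s,2}$, and
$$[f]=B(f,f)^{1/2},\qquad [f]_{\sigma,p}^p=\iint\frac{|\Delta f|^p}{|z|^{1+\sigma p}},\qquad \alpha=\sigma-\frac1p,\qquad r=\frac1{1-\alpha}.$$
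We use the standard embedding, multiplication, and duality theorems for these spaces [ST]. In particular, $|\Delta f|\le C[f]_{\sigma,p}|z|^\alpha$ and $W^{1-\sigma,p'}\subset L^{1/\alpha}$, where $p'$ is conjugate to $p$. Modulo constants, $\Lambda^2$ maps $W^{\sigma,p}$ isomorphically onto the dual of $W^{1-\sigma,p'}$. Hence
$$[f]_{\sigma,p}\le C\|f\|_\infty+C\sup\big\{B(f,\psi):\psi\in C^\infty,\ \|\psi\|_{W^{1-\sigma,p'}}\le1\big\}.\tag{2.4}$$
We also fix $s\in(\frac12,\sigma)$, so that $W^{\sigma,p}\subset H^s$.

### Energy

A *normalized curve* is an embedding $\gamma=\hat\gamma$ of finite energy. We write $\tau=\gamma'$ and $P=I-\tau\otimes\tau$. Then $|\bar\tau|^2=1-o_\tau^2$ and $E=o_\tau^2/(z^2|\bar\tau|^2)$. We quote four facts.

**(F1)** The energy is at least $4$, with equality only for round circles [FHW, A]. Moreover, $|\bar\tau|\ge1/C$; see [O] and [B2, Section 2].

**(F2)** Möbius transformations preserve the energy of a closed curve, except that the energy drops by $4$ if a point of the curve is sent to infinity [FHW, Theorem 2.1].

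**(F3)** At a normalized curve, the first variation in a direction $w$ with $w'\in H^{1/2}\cap L^\infty$ equals $\ell(w')$, where
$$\ell(\phi)=2\lim_{\varepsilon\to0}\iint_{|z|>\varepsilon}\Big(\frac{(\tau\cdot\phi)(x)}{z^2|\bar\tau|^2}-\frac{\bar\tau\cdot\bar\phi}{z^2|\bar\tau|^4}\Big).$$
If it vanishes for all smooth $w$, then the curve is smooth [BRS1].

**(F4)** Planar critical knots are round circles [H]; see also [B2].

Following [H], we split the first variation as
$$\ell(\phi)=Q(\tau,\phi)+2\iint E\,\Big((\tau\cdot\phi)(x)-(1+|\bar\tau|^{-2})\,\bar\tau\cdot\bar\phi\Big).\tag{2.5}$$
We use $\ell(\phi)$ also when $\int\phi\ne0$. Note that $\ell(\phi_j)\to\ell(\phi)$ if the $\phi_j$ are bounded in $H^{1/2}\cap L^\infty$ and converge to $\phi$ almost everywhere.

Since $Q(\tau,\tau)\le2\mathcal E$, formula (2.1) gives $[\tau]^2\le6\mathcal E+24$. So normalized curves of bounded energy subconverge uniformly to a normalized curve, and the tangents converge in $L^2$.

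In terms of $v=u'$ and $\phi=w'$, the double integral in $G_\gamma(u,w)$ is
$$g(v,\phi)=B(v,\phi)+\iint E\,\big(\Delta v\cdot\Delta\phi+|\bar\tau|^{-2}\,\bar v\cdot\bar\phi\big).$$
By (F1), (2.2), and (2.5),
$$g(\phi,\phi)\le C\big([\phi]^2+\|\phi\,S\tau\|_2^2\big),\qquad|\ell(\phi)|\le C\big([\phi]+\|\phi\|_\infty\big).\tag{2.6}$$

Finally, for any field $\tau\in H^{1/2}$ with $\|\tau\|_*<1$, not necessarily of unit length, we put $\beta=o_\tau^2$ and $\mathcal E_0(\tau)=\iint\beta(1-\beta)^{-1}z^{-2}$. Then
$$D\mathcal E_0(\tau)\phi=\iint\frac{2\{\tau,\phi\}}{(1-\beta)^2z^2},\qquad D^2\mathcal E_0(\tau)(\phi,\psi)=\iint\frac{2\{\phi,\psi\}}{(1-\beta)^2z^2}+\frac{8\{\tau,\phi\}\{\tau,\psi\}}{(1-\beta)^3z^2}.\tag{2.7}$$
For a normalized curve we have $\mathcal E_0(\tau)=\mathcal E(\gamma)$, and $D\mathcal E_0(\tau)\phi=\ell(\phi)$ whenever $\phi\perp\tau$ pointwise.

## 3 Gradients

Let $u$ be one of the two gradients at $\gamma$. Then $\int u\,\omega=0$; in the free case, test with constants. We regard $\tau=\mathcal D\gamma$ and $v=\mathcal Du$ as functions on the normalized curve $\hat\gamma$. By invariance under scaling and reparametrization,
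$$g(v,\phi)=\ell(\phi)\quad\text{for all }\phi\in W^{\sigma,p}\text{ with }\textstyle\int\phi=0.\tag{3.1}$$
In the projected case $v\perp\tau$, and (3.1) is required only for $\phi\perp\tau$. We abbreviate
$$n=g(v,v)^{1/2},\quad M=\|v\|_\infty,\quad K=[\tau]_{\sigma,p},\quad N=\log K,\quad\Sigma=\|S\tau\|_{2r}^2 .$$
Since $\iint|\Delta\tau|^2=2$, we have $K>2$ and $\Sigma\ge8$. Also $\|v\|_2\le[v]\le n$, and Lemma A.1 gives $\Sigma\le CK$.

**Theorem 3.1.** *The following estimates hold for both gradients.*

1. *$n\le C_0\,\mathcal E(\gamma)^{1/2}$ with an absolute constant $C_0$.*
2. *$[v-\frac13\tau]_{\sigma,p}\le C(\Sigma+MK)$.*
3. *$M\le\varepsilon+C_\varepsilon n^2N$ for every $\varepsilon>0$.*

*Proof.* 1. We have $n^2=\ell(v)$. Apply the Cauchy–Schwarz inequality to each term of (2.5). Then use $Q(\tau,\tau)\le2\mathcal E$, $Q(v,v)\le n^2$, and $\iint E|\bar v|^2|\bar\tau|^{-2}\le n^2$, together with Lemma 3.2 below.

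2. Put $f=v-\frac13\tau$. If $\phi$ is admissible in (3.1), then (2.1), (2.2), and (2.5) give
$$|B(f,\phi)|\le C(1+M)\int\big(1+(S\tau)^2\big)|\phi|\le C(\Sigma+MK)\|\phi\|_{1/\alpha}.\tag{3.2}$$
In the free case the claim now follows from (2.4).

In the projected case, let $\psi$ be as in (2.4). By Lemma 3.3 we can subtract a bounded constant from $\psi$ so that $\int P\psi=0$. Write $\psi=P\psi+b\tau$ with $b=\tau\cdot\psi$. The term $B(f,P\psi)$ is covered by (3.2), and $|B(\tau,b\tau)|\le C\Sigma$ by (2.3). Because $v\perp\tau$,
$$\Delta v\cdot\Delta(b\tau)=b(x)\,\Delta v\cdot\Delta\tau-\big(v(x)\cdot\Delta\tau\big)\big(\tau(y)\cdot\Delta\psi+\Delta\tau\cdot\psi(x)\big).$$
Hölder's inequality gives
$$|B(v,b\tau)|\le C\|Sv\|_{2r}\Sigma^{1/2}+CM(K+\Sigma).$$
We have $Sv\le Sf+S\tau$. Since $[f]\le C$ by part 1, Lemma A.1 yields $\|Sf\|_{2r}^2\le C[f]_{\sigma,p}$. Altogether,
$$[f]_{\sigma,p}\le C(\Sigma+MK)+C\big([f]_{\sigma,p}\Sigma\big)^{1/2}.$$
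The left side is finite by [RS], so the last term can be absorbed.

3. Part 2 gives $[v]_{\sigma,p}\le CK(1+M)$. Lemma A.2(i) with $\delta^\alpha=\varepsilon'/K$ then gives $M\le C_{\varepsilon'}n\sqrt N+C\varepsilon'(1+M)$. Choose $\varepsilon'$ small and apply Young's inequality. ∎

### Details

**Lemma 3.2.** *If $\phi\in W^{\sigma,p}$ and $\int\phi=0$, then $\iint E\,|\phi(x)|^2\le C\,g(\phi,\phi)$ with an absolute constant $C$.*

*Proof.* Let $w'=\phi$ and $d=|\gamma(x)-\gamma(y)|$. Then $g(\phi,\phi)=\iint(U+W)$ with $U=|\Delta\phi|^2/d^2$ and $W=E|\Delta w|^2/d^2$.

Where $d\ge|z|/8$, we have $E|\phi(x)|^2\le2W+128\,z^{-2}|\phi(x)-\bar\phi|^2$. The integral of the last term is at most $64[\phi]^2$.

Where $d<|z|/8$, put $x_\vartheta=x+\vartheta d/2$ for $\vartheta\in[0,1]$. The chord between $x_\vartheta$ and $y$ has length in $[d/2,3d/2]$, and their intrinsic distance is at least $7d$. Hence $E(x_\vartheta,y)\ge1/(3d^2)$. From $w(x_1)-w(x)=\frac d2\int_0^1\phi(x_\vartheta)\,d\vartheta$ we obtain
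$$|\phi(x)|\le|\phi(x)-\phi(y)|+\int_0^1|\phi(x_\vartheta)-\phi(y)|\,d\vartheta+\frac2d\big(|w(x)-w(y)|+|w(x_1)-w(y)|\big).$$
Since $E\le d^{-2}$, this implies
$$E|\phi(x)|^2\le C\Big(U(x,y)+\int_0^1U(x_\vartheta,y)\,d\vartheta+W(x,y)+W(x_1,y)\Big).$$
For fixed $y$ and $\vartheta$, the map $x\mapsto x_\vartheta$ is a Lipschitz homeomorphism of $\mathbb T$ with derivative in $[\frac12,\frac32]$. Integration finishes the proof. ∎

**Lemma 3.3.** *The matrix $\Theta=\int P$ satisfies $|\Theta^{-1}|\le C$. For either gradient there is $c\in\mathbb R^m$ with $|c|\le C$ such that*
$$\Big|\ell(\phi)+c\cdot\int\phi\Big|\le Cn\Big(g(\phi,\phi)^{1/2}+\Big|\int\phi\Big|\Big)\quad\text{for all }\phi\in W^{\sigma,p}\text{ with }\phi\perp\tau.$$

*Proof.* If the first claim failed, compactness would give a normalized curve with singular $\Theta$. Such a curve lies in a line, which is impossible for a closed embedding. For the second claim, define $c\cdot\xi=-\ell(P\Theta^{-1}\xi)$, test (3.1) with $\phi-P\Theta^{-1}\int\phi$, and use (2.6). ∎

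## 4 Long-time existence

Along either flow we have $\frac d{dt}\mathcal E(\gamma_t)=-n^2$. Let $L$ be the length of $\gamma_t$, and let $\mathcal L(t)=\int_0^tn$ be the $G$-length of the trajectory.

**Proposition 4.1.** *The function $N$ is locally Lipschitz continuous. There is $\varepsilon_0>0$, depending on the same data as $C$, such that almost everywhere*
$$|\dot N|\le C+Cn^2N,\tag{4.1}$$
$$\dot N\le Cn^2N\quad\text{if }\ \Sigma<\varepsilon_0K.\tag{4.2}$$

*Proof.* In the original parametrization,
$$K^p=L^{\alpha p}\iint\frac{|\tau(x)-\tau(y)|^p}{\varrho_\gamma^{1+\sigma p}}\,\omega(x)\,\omega(y),\qquad\partial_t\tau=-v+(\tau\cdot v)\,\tau .$$
The map $t\mapsto\tau$ is $C^1$ into $W^{\sigma,p}$. The logarithmic derivatives of $L$, $\varrho_\gamma$, and $\omega$ are bounded by $M$, so they contribute $O(MK)$ to $\dot K$. By (2.3), so does the term $(\tau\cdot v)\tau$. Writing $v=\frac13\tau+f$ and using Hölder's inequality, we get $|\dot K+\frac13K|\le[f]_{\sigma,p}+CMK$. Theorem 3.1 turns this into
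$$|\dot N+\tfrac13|\le C\,\Sigma/K+C\varepsilon+C_\varepsilon n^2N .$$
Both claims follow. ∎

**Proposition 4.2.** *For $t\ge0$ we have $N(t)\le C\big(N(0)+\mathcal L(t)\big)$.*

We defer its proof to the end of this section.

*Proof of Theorem 1.1.* Consider a trajectory on a bounded interval between $0$ and $T$, where $T$ has either sign. By Theorem 3.1(1), $\mathcal E(\gamma_t)\le e^{C_0^2|t|}\mathcal E(\gamma_0)$. So $n$ and the constants above are bounded on this interval. By (4.1) and Gronwall's lemma, $K$ is bounded. By Theorem 3.1, so are $M$ and $[v]_{\sigma,p}$.

Since $\partial_t\log|\gamma_t'|=-\tau\cdot v$, the speed is bounded above and below. Therefore $\tau$ and $v$ are bounded in the algebra $W^{\sigma,p}$ also in the original parametrization. The same follows for $\log|\gamma_t'|$ by integration in time, and then for $u'=|\gamma_t'|\,v$. As $\int u\,\omega=0$, the velocity is bounded in $\mathcal X$.

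Thus $\gamma_t$ has a limit in $\mathcal X$ as $t\to T$. The limit is immersed, and it is embedded by (F1). The trajectory therefore extends beyond $T$. The growth bound follows from Proposition 4.2 and $\mathcal L(t)\le(t\,\mathcal E(\gamma_0))^{1/2}$. ∎

For later use we record that
$$|\partial_t\log L|\le n,\qquad\|\partial_t\gamma_t\|_\infty\le Ln,\qquad\|\hat\gamma_t-\hat\gamma_{t'}\|_\infty\le4\,|\mathcal L(t)-\mathcal L(t')|.\tag{4.3}$$
The first two bounds follow from $\|v\|_1\le n$. For the third, write $(\gamma_t-\gamma_t(0))/L=\hat\gamma_t\circ\varsigma_t$, where $\varsigma_t$ is the normalized arc length. The left side and $\varsigma_t$ both move with speed at most $2n$, and $\hat\gamma_t$ is $1$-Lipschitz.

### Details

*Proof of Proposition 4.2.* Fix an arc $I$ of the parameter circle. Let $|I|$ be its length on $\hat\gamma_t$, and let $\beta=o_\tau^2$ on it. Assume $|I|\le\frac14$.

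On each arc $J\supset I$ with $|J|\le2|I|$ we have $E\ge\beta/(8|I|^2)$ and $|\bar v_J-\bar v_I|\le Cn$. These arcs form a set of measure at least $|I|^2/2$. Since $\iint E|\bar v|^2\le n^2$, it follows that $\beta|\bar v_I|^2\le Cn^2$.

Now $1-\beta$ is the squared ratio of chord and arc. Differentiating it gives $\dot\beta=2\beta\,\bar\tau\cdot\bar v-2|\bar\tau|^2\{\tau,v\}$. Also $|\partial_t\log|I||\le|\overline{\tau\cdot v}|+n$. With $o_v\le n$ we conclude that
$$|\dot\beta|\le Cn,\qquad|\partial_t\log|I||\le Cn\beta^{-1/2}.\tag{4.4}$$

Let $t_1<t_2$ satisfy $\mathcal L(t_2)-\mathcal L(t_1)\le\varepsilon_1$. Suppose that $\Sigma\ge\varepsilon_0K$ and $K^{-1/\alpha}\le\frac18$ at a time $t\in[t_1,t_2]$. Lemma A.1 provides an arc with $|I|=K(t)^{-1/\alpha}$ and $\beta\ge\delta^2$. If $\varepsilon_1$ is small in terms of $\delta$, then (4.4) and continuity show that this arc has $\beta\ge\delta^2/2$ and $|I|\le2K(t)^{-1/\alpha}$ at time $t_1$. But $\beta\le CK(t_1)^2|I|^{2\alpha}$ at that time. Hence $K(t)\le CK(t_1)$.

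So there is $C_1$ such that (4.2) applies whenever $N(t)>N(t_1)+C_1$. This gives
$$N(t_2)\le\big(N(t_1)+C_1\big)\exp\Big(C\int_{t_1}^{t_2}n^2\Big).$$
Divide $[0,t]$ into at most $1+\mathcal L(t)/\varepsilon_1$ such intervals, and use $\int_0^\infty n^2\le\mathcal E(\gamma_0)$. ∎

## 5 A gradient inequality in the energy space

Call a normalized curve *$\varepsilon$-critical with multiplier $c\in\mathbb R^m$* if
$$\Big|\ell(A\tau)+c\cdot\int A\tau\Big|\le\varepsilon\|A\|_{H^{1/2}}$$
for all smooth fields $A$ of antisymmetric matrices. The next theorem needs no uniform convergence of the tangents, which is essential in Section 6.

**Theorem 5.1.** *Let $\gamma_k$ be normalized curves of bounded energy that are $\varepsilon_k$-critical with bounded multipliers $c_k$, where $\varepsilon_k\to0$. Suppose that $\gamma_k\to\gamma_*\in\mathcal C$ uniformly and that $\|\tau_k-\tau_*\|_*\to0$. Then $\gamma_*$ is a critical knot, and there are $\theta<1$ and $C$ such that, along a subsequence,*
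$$|\mathcal E(\gamma_k)-\mathcal E(\gamma_*)|^\theta\le C\varepsilon_k .$$

*Proof.* Here constants may depend on the sequence. We may assume $c_k\to c_*$. Let $\mathsf H^s=H^s\times\mathbb R^m$ and $X_*=(\tau_*,c_*)$. With $\zeta^\circ=\zeta/|\zeta|$, define near $X_*$
$$F(\zeta,c)=\mathcal E_0(\zeta^\circ)+c\cdot\int\zeta^\circ+\tfrac16\big([\,|\zeta|\,]^2+\||\zeta|-1\|_2^2\big).$$
The space $H^s$ is an algebra that multiplies $H^{1-s}$, and $\iint z^{-2}o_fo_g\le C\|f\|_{H^s}\|g\|_{H^{1-s}}$. So (2.7) shows that $DF$ is an analytic map into the dual of $\mathsf H^{1-s}$.

By Lemma 5.2, the functional $\mathcal F_*=D\mathcal E_0(\tau_*)+c_*\cdot\int$ annihilates all fields $A\tau_*$. By approximation it annihilates all normal fields in $H^{1-s}$, since $P\psi=(\psi\otimes\tau_*-\tau_*\otimes\psi)\tau_*$. Thus $DF(X_*)=0$.

**Claim 1:** *The Hessian $\mathcal A=D^2F(X_*)\colon\mathsf H^s\to(\mathsf H^{1-s})'$ is Fredholm of index zero.*

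By (2.7), $D^2\mathcal E_0(\tau_*)-Q$ is bounded on $L^\infty\times H^{1-s}$. The term containing the second derivative of $\zeta\mapsto\zeta^\circ$ is bounded on $H^{s'}\times H^{1-s}$ for $\frac12<s'<s$. Both are compact. Up to compact terms, $\mathcal A$ is therefore
$$\tfrac13B(P\phi,P\psi)+\tfrac13B(\tau_*\cdot\phi,\tau_*\cdot\psi).$$
For a scalar $a\in H^s$ we have
$$B(a\phi,\psi)-B(\phi,a\psi)=\iint z^{-2}\Delta a\,\big(\phi(x)\cdot\Delta\psi-\Delta\phi\cdot\psi(x)\big).$$
By Lemma A.1 for the exponents $(s,2)$, this is at most $C(\|\phi\|_\infty+[\phi]^{1/2}\|\phi\|_{H^s}^{1/2})\|\psi\|_{H^{1-s}}$, so it is compact too. Hence $\mathcal A$ is a compact perturbation of $\frac13B$.

**Claim 2:** *There is a finite-dimensional analytic reduction of $F$, and $\gamma_*$ is a critical knot.*

The first two summands of $F$ depend on $\zeta$ only through $\zeta^\circ$, and the third only through $|\zeta|$. So $\mathcal A$ decouples normal and tangential fields, and its kernel consists of pairs $(\phi,d)$ with $\phi\perp\tau_*$. Let $\Pi(\zeta,c)=(\Pi_0\zeta,c)$, where $\Pi_0$ truncates the Fourier series at an order so high that $\Pi$ is injective on this kernel. For $\xi$ in the range of $\Pi$, equipped with the $L^2$-norm, put
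$$F_\xi(\zeta,c)=F(\zeta,c)+\tfrac\mu2|\Pi(\zeta^\circ,c)-\xi|^2,\qquad\xi_*=\Pi X_* .$$
The Hessian of $F_{\xi_*}$ at $X_*$ is $\mathcal A+\mu\mathcal W$, where $\mathcal W$ has finite rank and is definite on $\ker\mathcal A$. Since $\mathcal A$ is symmetric, this Hessian is invertible for small $\mu>0$. Fix such a $\mu$.

By the implicit function theorem, for $\xi$ near $\xi_*$ the function $F_\xi$ has a unique critical point $X(\xi)$ near $X_*$, and $X(\xi)$ is analytic in $\xi$. Testing with $(|\zeta|-1)\zeta^\circ$ shows that its first component has unit length. The function $f(\xi)=F_\xi(X(\xi))$ is analytic, and $\nabla f(\xi)=\mu(\xi-\Pi X(\xi))$.

Small translates $X^a=(\tau_*(\cdot+a),c_*)$ are critical for $F$, so $X^a=X(\Pi X^a)$. The right side is analytic in $a$. Hence $\tau_*$ is smooth; this is the parameter trick of [An]. Every smooth $w$ can now be written as $w_0+b\tau_*+\lambda\gamma_*$ with $w_0'\perp\tau_*$: take $\lambda=\int\tau_*\cdot w'$ and $b'=\tau_*\cdot w'-\lambda$. Invariance under reparametrization and scaling gives $D\mathcal E(\gamma_*)w=\mathcal F_*(w_0')=0$. This proves Claim 2.

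Put $\xi_k=\Pi(\tau_k,c_k)$ and $(\tilde\tau_k,\tilde c_k)=X(\xi_k)$, which tends to $X_*$ in $\mathsf H^s$. Dropping the index $k$, let
$$h=\tau-\tilde\tau,\qquad d=c-\tilde c,\qquad\delta=[h]+\|h\|_2+|d| .$$
We know that $\delta$ is bounded, that $|h|\le2$, and that $\|h\|_*+\|h\|_2\to0$.

**Claim 3:** *$\delta\le C\varepsilon_k$ for large $k$.*

Suppose that $\varepsilon_k=o(\delta)$ along a subsequence. We may assume that $(h,d)/\delta$ converges weakly in $\mathsf H^{1/2}$ to $(\chi,d_*)$. Since $(\tau+\tilde\tau)\cdot h=0$, we have $\chi\perp\tau_*$.

Let $\mathcal T(\tau)A=D\mathcal E_0(\tau)(A\tau)$. Subtracting the equations for $X(\xi_k)$ from the hypothesis gives $\int h+\mu d=0$ and
$$\Big|\big(\mathcal T(\tau)-\mathcal T(\tilde\tau)\big)A+c\cdot\!\int\!Ah+d\cdot\!\int\!A\tilde\tau+\mu\!\int\!\Pi_0h\cdot A\tilde\tau\Big|\le\varepsilon_k\|A\|_{H^{1/2}}.\tag{5.1}$$
For any field $\tau$, antisymmetry gives
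$$\{\tau,A\tau\}=-\bar\tau\cdot\overline{(A-\bar A)(\tau-\bar\tau)}.\tag{5.2}$$

*The weak limit vanishes.* Fix a smooth $A$. By (2.7) and (5.2), the second derivative of $\mathcal T(\cdot)A$ along the segment from $\tilde\tau$ to $\tau$ is at most
$$C\iint|z|^{-1}o_h(o_h+|\bar h|)\le C[h]\,\|h\|_2=o(\delta).$$
Dividing (5.1) by $\delta$, we get in the limit
$$D^2\mathcal E_0(\tau_*)(A\tau_*,\chi)+\mathcal F_*(A\chi)+d_*\cdot\!\int\!A\tau_*+\mu\!\int\!\Pi_0\chi\cdot A\tau_*=0,\qquad\int\chi+\mu d_*=0 .$$
Since $\mathcal F_*$ annihilates normal fields, $\mathcal F_*(A\chi)=-\mathcal F_*((A\tau_*\cdot\chi)\tau_*)$. This is exactly the contribution of the second derivative of $\zeta\mapsto\zeta^\circ$ to $\mathcal A$. Together with $\chi\perp\tau_*$, the two equations thus say that $(\chi,d_*)\in\mathsf H^{1-s}$ annihilates the range of $\mathcal A+\mu\mathcal W$. So $(\chi,d_*)=0$.

Consequently $d=o(\delta)$, and $h=o(\delta)$ in $H^{s'}$ for all $s'<\frac12$ and in $L^q$ for all $q<\infty$. Moreover $\|\Lambda h\|_2=\delta+o(\delta)$. Since $S\tilde\tau$ and $\Lambda\tilde\tau$ are bounded in some $L^q$ with $q>2$, we have
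$$\|h\,S\tilde\tau\|_2+\big\||h|\,\Lambda\tilde\tau\big\|_2=o(\delta).\tag{5.3}$$

*A test field that detects $h$.* The matrices $(\Lambda h\otimes\tau-\tau\otimes\Lambda h)/\delta$ tend weakly to zero in $L^2$. Choose smooth antisymmetric $A=A_k$ of mean zero such that $\Lambda A$ differs from them by $o(1)$ in $L^2$. Then $A_k\rightharpoonup0$ in $H^{1/2}$, and (5.1) gives $(\mathcal T(\tau)-\mathcal T(\tilde\tau))A=o(\delta)$. We show that this quantity equals $\frac13\delta+o(\delta)$, which is a contradiction.

Write
$$\mathcal T(\tau)A=Q(\tau,A\tau)+2\iint z^{-2}\big((1-\beta)^{-2}-1\big)\{\tau,A\tau\}.$$
By (5.2), (2.2), and (5.3), the values of the last term at $\tau$ and at $\tilde\tau$ differ by at most
$$C\iint z^{-2}o_A\big(o_h^2+o_{\tilde\tau}(o_h+|\bar h|)\big)\le C[A]\big(\|h\|_*[h]+\|h\,S\tilde\tau\|_2\big)=o(\delta).$$
By (2.1) we may replace $3Q(\tau,A\tau)$, at the cost of $o(\delta)$ in the difference, by
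$$\int\Lambda\tau\cdot\Lambda(A\tau)=\int\Lambda\tau\cdot\big((\Lambda A)\tau+\mathcal H(A,\tau)\big).$$
Here $\mathcal H$ is the commutator of Lemma A.3, and we used $\Lambda\tau\cdot A\Lambda\tau=0$. The difference of these expressions at $\tau$ and $\tilde\tau$ is
$$\int\Lambda h\cdot(\Lambda A)\tau+\Lambda\tilde\tau\cdot(\Lambda A)h+\Lambda h\cdot\mathcal H(A,h)+\Lambda h\cdot\mathcal H(A,\tilde\tau)+\Lambda\tilde\tau\cdot\mathcal H(A,h).$$
The second term is $o(\delta)$ by (5.3). The third and fourth are $o(\delta)$ because $\mathcal H(A,h)$ and $\mathcal H(A,\tilde\tau)$ tend to zero in $L^2$, by Lemma A.3. By the same lemma, $\mathcal H(A,h)/\delta$ is bounded in $L^2$ and tends to zero in $L^1$, hence weakly in $L^2$. As $\Lambda\tilde\tau$ converges in $L^2$, the fifth term is $o(\delta)$.

The first term equals $(\|\Lambda h\|_2^2-\|\tau\cdot\Lambda h\|_2^2)/\delta+o(\delta)$. Since $|\tau|=|\tilde\tau|=1$,
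$$\tau\cdot\Lambda h=-\tfrac12\mathcal H(h,h)-\mathcal H(h,\tilde\tau)-h\cdot\Lambda\tilde\tau .$$
This is $o(\delta)$ in $L^2$ by Lemma A.3 and (5.3). So the first term is $\delta+o(\delta)$, which proves Claim 3.

**Claim 4:** *$|\mathcal E(\gamma_k)-f(\xi_k)|\le C\delta^2$.*

By (2.7) and Taylor's theorem, this difference is $\tilde{\mathcal F}(h)+O(\delta^2)$, where $\tilde{\mathcal F}=D\mathcal E_0(\tilde\tau)+\tilde c\cdot\int$. On fields $\psi\perp\tilde\tau$ we have $\tilde{\mathcal F}(\psi)=\mu\int\Pi_0h\cdot\psi$. So the normal part of $h$ contributes $O(\delta^2)$. The tangential part is $-\frac12|h|^2\tilde\tau$. It is $O(\delta^2)$ in $H^{1-s}$, since $H^{1/2}\cdot H^{1/2}\subset H^{1-s}$, and $\tilde{\mathcal F}$ is bounded on that space. This proves Claim 4.

Finally, Łojasiewicz's inequality for analytic functions of finitely many variables provides $\theta\in[\frac12,1)$ with
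$$|f(\xi_k)-f(\xi_*)|^\theta\le C|\nabla f(\xi_k)|\le C\delta .$$
As $f(\xi_*)=\mathcal E(\gamma_*)$, Claims 3 and 4 finish the proof. ∎

### Details

Call a matrix field *conformal* if it is the sum of a scalar multiple $aI$ of the identity and an antisymmetric field.

**Lemma 5.2 (Weak limits).** *Let $\gamma_k\to\gamma$ uniformly, where the curves are normalized and have bounded energy. Then $\ell_k(A\tau_k)\to\ell(A\tau)$ for every smooth conformal $A$. If $\ell_k(A\tau_k-\int A\tau_k)\to0$ for all such $A$, then $\gamma$ is a critical knot.*

*Proof.* Symmetrizing (F3) in $x$ and $y$, we get
$$\ell(A\tau)=\iint\frac{a(x)+a(y)-2\bar a}{z^2|\bar\tau|^2}-\frac{2\,\bar\tau\cdot\overline{(A-\bar A)(\tau-\bar\tau)}}{z^2|\bar\tau|^4}.$$
The integrand is at most $C(1+\sqrt E)$ in modulus. Along the sequence it is thus bounded in $L^2$, and it converges pointwise. This proves the first claim.

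Under the additional hypothesis, (2.6) yields $c\in\mathbb R^m$ with $\ell(A\tau)=c\cdot\int A\tau$ for all smooth conformal $A$. A smooth $\phi$ equals $A\tau$ for
$$A=(\tau\cdot\phi)I+\phi\otimes\tau-\tau\otimes\phi\in H^{1/2}\cap L^\infty .$$
Mollifying $A$ and using the remark after (2.5), we obtain $\ell(\phi)=c\cdot\int\phi$. Now apply (F3). ∎

## 6 Asymptotics

*Proof of Theorem 1.2.* Constants may now depend on $\gamma_0$. We begin with a remark that applies to both flows.

$(*)$ If $K(t_k)$ is bounded and $n(t_k)\to0$, then Theorem 5.1 applies to a subsequence of $\hat\gamma_{t_k}$ with $\varepsilon_k=Cn(t_k)$.

Indeed, a subsequence converges in $C^1$ to a curve in $\mathcal C$. The curves are $Cn(t_k)$-critical by Lemma 3.3, (2.6), and Lemma A.2.

**Step 1: A criterion for convergence.** Suppose that for some integer $k\ge2$,
$$(\mathcal E(\gamma_t)-\mathcal E_\infty)^{1-1/k}\le k\,N(t)\,n(t)\quad\text{for all }t\ge k.$$
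As long as $\mathcal E>\mathcal E_\infty$, Proposition 4.2 gives
$$\dot{\mathcal L}=n\le\frac{kNn^2}{(\mathcal E-\mathcal E_\infty)^{1-1/k}}\le-Ck^2(1+\mathcal L)\,\frac d{dt}(\mathcal E-\mathcal E_\infty)^{1/k}.$$
Once $\mathcal E=\mathcal E_\infty$, we have $n=0$. Hence $\mathcal L$ is bounded, and so is $K$. By (4.3), the length has a positive limit, and $\gamma_t$ and $\hat\gamma_t$ converge uniformly. The limit of $\hat\gamma_t$ is critical by $(*)$. So the trajectory converges.

From now on, assume that it does not. Then there are times $t_k\ge k$ with
$$k\,N(t_k)\,n(t_k)<(\mathcal E(\gamma_{t_k})-\mathcal E_\infty)^{1-1/k}.\tag{6.1}$$
In particular, $N(t_k)n(t_k)\to0$. Moreover, for curves with the energies $\mathcal E(\gamma_{t_k})$, the conclusion of Theorem 5.1 with $\varepsilon_k=CN(t_k)n(t_k)$ fails along every subsequence.

**Step 2: The free flow.** A *frame* is a sequence of orientation-preserving Möbius transformations $\Phi_k$ whose stretch factors on $\hat\gamma_{t_k}$ satisfy
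$$\max|D\Phi_k|\le K(t_k)^b\min|D\Phi_k|<\infty$$
with $b$ independent of $k$. Given a frame, let $\gamma_k$ be the normalization of $\Phi_k\circ\hat\gamma_{t_k}$. We pass to subsequences freely.

By Lemmas 6.1 and 5.2, $\gamma_k$ converges uniformly to a critical knot $\eta$. By Lemma 6.1 and (2.6), $\gamma_k$ is $CN(t_k)n(t_k)$-critical with bounded multipliers. So Theorem 5.1 and (6.1) show that $\|\gamma_k'-\eta'\|_*$ stays away from zero.

Since $\gamma_k'\to\eta'$ in $L^2$ and $\eta'$ is continuous, there are arcs of length $\rho_k\to0$ on which the oscillation of $\gamma_k'$ is at least some $\delta>0$. The bound $[\gamma_k']_{\sigma,p}\le K(t_k)^C$ from Lemma 6.1 implies $\rho_k\ge K(t_k)^{-C}$.

The blow-up of Lemma 6.2 increases the ratio of the stretch factors by at most $C\rho_k^{-2}$. It therefore produces a new frame. The limit $\tilde\eta$ in this frame is again critical. It is not a circle, and
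$$\mathcal E(\eta)+\mathcal E(\tilde\eta)-4\le\mathcal E_\infty .$$

Apply this construction to the identity frame to get a frame with non-circular limit $\eta_1$. Apply it to that frame to get $\eta_2$. This proves the energy inequality in (a). The topological statement follows from Lemma 6.3.

**Step 3: The projected flow.** By $(*)$ and (6.1), $K$ is unbounded. We claim that there is a new sequence of times along which
$$K\to\infty,\qquad n\to0,\qquad\Sigma\ge\varepsilon_0K .$$
Otherwise $n$ is bounded below at all times at which $K$ is large and $\Sigma\ge\varepsilon_0K$. Then (4.1) and (4.2) give $\dot N\le Cn^2N$ whenever $N$ is large. Since $\int_0^\infty n^2<\infty$, this would make $N$ bounded.

Along this sequence, Lemma A.1 provides arcs of length $\rho_k=K^{-1/\alpha}$ with $o_\tau\ge\delta$. Lemmas 6.2, 6.4, and 6.3 now prove (b). ∎

*Proof of Corollary 1.3.* By symmetry and uniqueness, a planar curve evolves by the flow within its plane. So part 1 follows from Theorem 1.2 with $m=2$ and (F4).

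Suppose that $\gamma_k$ are normalized non-circular critical knots with $\mathcal E(\gamma_k)\to4$. A subsequence converges to a circle. If the tangents converge in BMO, then Theorem 5.1 with $\varepsilon_k=0$ gives $\mathcal E(\gamma_k)=4$. If not, Lemma 6.2 gives a non-circular curve of energy at most $4$. Both contradict (F1), so $\mathcal E_*>4$. The rest of part 2 holds because $\mathcal E_\infty<\mathcal E(\gamma_0)$ on nonconstant trajectories.

For part 3, recall that every summand of an unknot is an unknot, and that a prime knot has no summand $\eta_1\#\eta_2$ with both factors knotted. Conversely, a non-round critical unknot is a stationary point of the flows. ∎

### Details

**Lemma 6.1 (Change of frame).** *Let $\gamma\in\mathcal C$ be normalized, and let $n$ refer to its free gradient. Let $\Phi$ be a Möbius transformation with $\max|D\Phi|\le K^b\min|D\Phi|<\infty$ on $\gamma$. Then the normalization $\tilde\gamma$ of $\Phi\circ\gamma$ satisfies $[\tilde\tau]_{\sigma,p}\le K^C$ and*
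$$\Big|\tilde\ell\Big(A\tilde\tau-\int A\tilde\tau\Big)\Big|\le CNn\,\|A\|_{H^{1/2}}$$
*for all smooth matrix fields $A$. Here $C$ also depends on $b$.*

*Proof.* Assume that $\Phi$ is not a similarity; for a similarity only the final estimate below is needed. Translate the pole of $\Phi^{-1}$ to the origin. Up to a similarity and a reparametrization, $\gamma=\tilde\gamma/\varrho^2$ with $\varrho=|\tilde\gamma|$. Shift the parameter so that $\varrho$ attains its minimum $d$ at $x=0$. By the hypothesis and (F1),
$$d\ge K^{-C},\qquad\varrho(x)\ge(d+|x|)/C,\qquad\int\varrho^{-1}\le CN .$$
Put $\mathbf n=\tilde\gamma/\varrho$ and $O=I-2\,\mathbf n\otimes\mathbf n$. Then $\tilde\tau=O\tau$ and $|O'|\le C/d$, and the change of parameter is $K^b$-bi-Lipschitz. This proves the first claim.

Let $q=N+2/\alpha$, so that $K^{1/q}\le e$ and $q\le CN$. Let $\tilde\phi=A\tilde\tau-\int A\tilde\tau$. Lemma A.2 gives
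$$[\tilde\phi]+\|\tilde\phi\|_q\le C\big([A]+\|A\|_q\big)\le C\sqrt N\,\|A\|_{H^{1/2}}.\tag{6.2}$$
Let $\tilde w$ be the primitive of $\tilde\phi$ with $\tilde w(0)=0$. The corresponding variation of $\gamma$ is $\varrho^{-2}O\tilde w$. Its derivative with respect to the arc length of $\gamma$ is
$$\phi=O\tilde\phi+(\varrho O'-2\varrho'O)\,\mathbf w,\qquad\mathbf w=\tilde w/\varrho .$$
The matrix in parentheses is a polynomial in $\mathbf n$ and $\tilde\tau$. By (F2) and (3.1), $|\tilde\ell(\tilde\phi)|=|\ell(\phi)|\le n\,g(\phi,\phi)^{1/2}$.

Hölder's inequality and $d^{-1/q}\le C$ give
$$\|\mathbf w\|_\infty\le C\|\tilde\phi\|_q,\qquad\int|\tilde\phi|^2\varrho^{-1}\le CN\|\tilde\phi\|_q^2 .$$
We also have $(S\mathbf n)^2\le C/\varrho$ and $\varrho|\mathbf w'|\le|\tilde\phi|+|\mathbf w|$. Splitting the integral at $|z|=\varrho(x)/2$, we find
$$[\mathbf w]^2\le C\int\big(\varrho|\mathbf w'|^2+\|\mathbf w\|_\infty^2\varrho^{-1}\big)\le CN\|\tilde\phi\|_q^2 .$$
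The product rule for differences therefore yields
$$[\phi]+\|\phi\|_q\le C\big([\tilde\phi]+\sqrt N\|\tilde\phi\|_q\big)\tag{6.3}$$
in the parameter of $\tilde\gamma$.

Passing to the parameter of $\gamma$ changes $\|\phi\|_q$ by a factor of at most $K^{b/q}\le C$. It changes $[\phi]$ by a bounded factor, by (F1) and the Möbius invariance of $\omega(x)\omega(y)/|\gamma(x)-\gamma(y)|^2$. Finally, $g(\phi,\phi)^{1/2}\le C([\phi]+\|\phi\|_q)$ by (2.6) and Lemma A.2(iii). Combine this with (6.2) and (6.3). ∎

For curves defined on $\mathbb R$ we use the notation of Section 2 with $(x,z)\in\mathbb R^2$. In that setting $B=3Q$ exactly.

**Lemma 6.2 (Blow-up).** *Let normalized curves $\gamma_k$ converge uniformly to $\eta$, with $\mathcal E(\gamma_k)\to\mathcal E_\infty<\infty$. Suppose that $o_{\tau_k}\ge\delta>0$ on arcs $[x_k,x_k+\rho_k]$ with $\rho_k\to0$. Then a subsequence of*
$$\Gamma_k(x)=\rho_k^{-1}\big(\gamma_k(x_k+\rho_kx)-\gamma_k(x_k)\big)$$
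*converges locally uniformly to a bi-Lipschitz curve $\Gamma\colon\mathbb R\to\mathbb R^m$ of unit speed.*

*Let $\Psi$ be an orientation-preserving Möbius transformation with $\Psi(\infty)=0$ and pole off $\Gamma$. Then the closed curves $\Psi\circ\Gamma_k$, parametrized with constant speed, converge uniformly and in length to the closure $\tilde\eta$ of $\Psi\circ\Gamma$. This curve is not a circle, and $\mathcal E(\eta)+\mathcal E(\tilde\eta)-4\le\mathcal E_\infty$.*

*Proof.* The bounds on $[\tau_k]$ and $|\bar\tau_k|^{-1}$ are scale invariant. So $\Gamma_k'$ subconverges in $L^2_{\rm loc}$. The limit has oscillation at least $\delta$ on $[0,1]$. Hence $\Gamma$ is not a line, and $\tilde\eta$ is not a circle.

By (F1), $|D\Psi(\Gamma_k(x))|\le C/(1+x^2)$ for $|x|\le1/(2\rho_k)$ and large $k$. Dominated convergence gives the statement on $\Psi\circ\Gamma_k$.

Fatou's lemma on the regions $|z|<\sqrt{\rho_k}$ and $|z|>\sqrt{\rho_k}$ gives $\mathcal E(\Gamma)+\mathcal E(\eta)\le\mathcal E_\infty$. Now use (F2). ∎

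**Lemma 6.3 (Summands).** *In Lemma 6.2, let $m=3$ and let $k$ be large. If $\tilde\eta$ is smooth, then it is a summand of $\gamma_k$. If $\eta$ is smooth as well, then $\eta\#\tilde\eta$ is a summand of $\gamma_k$.*

*Proof.* Suppose that piecewise $C^1$ knots $\kappa_k$ converge uniformly and in length to a smooth knot $\kappa$. Their nearest-point projections onto $\kappa$ have degree one, and the total variations of these projections tend to the length of $\kappa$. By the area formula, some regular value has exactly one preimage. So $\kappa_k$ lies in a tubular neighborhood of $\kappa$ and meets a meridian disc once, transversally. Hence $\kappa$ is a summand of $\kappa_k$. This gives the first claim.

For small $\varepsilon$, the part of $\tilde\eta$ in the shell $\{\varepsilon\le|X|\le2\varepsilon\}$ is shorter than $3\varepsilon$. The same then holds for $\Psi\circ\Gamma_k$ with large $k$. By the area formula, some sphere about $0$ in this shell meets that curve transversally in exactly two points. Let $\varepsilon=\varepsilon_k\to0$ so slowly that this remains true and $\rho_k/\varepsilon_k\to0$.

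Closing both pieces by a shortest arc on the sphere, we write the knot as a connected sum. The outer summand converges uniformly and in length to $\tilde\eta$. In the original coordinates, the other summand arises from $\gamma_k$ by a change inside a ball of radius $O(\rho_k/\varepsilon_k)$. By (F1), it converges uniformly and in length to $\eta$. Apply the first paragraph to both. ∎

**Lemma 6.4.** *In Lemma 6.2, suppose that $\gamma_k\in\mathcal C$, that $\rho_k=K_k^{-1/\alpha}$, and that the norms $n_k$ of the projected gradients tend to zero. Then $\tilde\eta$ is a critical knot.*

*Proof.* Let $T=\Gamma'$. The rescaled tangents have $W^{\sigma,p}$-seminorm one. So they converge locally uniformly and are locally bounded in $H^s$. By Lemma A.1 and Fatou's lemma, $ST\in L^2\cap L^{2r}$.

**Claim 1:** *$D\mathcal E_0(T)P\psi=0$ for all $\psi\in H^1(\mathbb R)$.*

By density, let $\psi\in C_c^\infty$. The fields $\phi_k=P_k\,\psi((\cdot-x_k)/\rho_k)$ are bounded in $H^{1/2}\cap L^\infty$, and $\int\phi_k\to0$. By Lemma 3.3, $D\mathcal E_0(\tau_k)\phi_k\to0$. Rescale the integral (2.7). The region $|z|<\varepsilon$ contributes $O(\varepsilon^{2s-1})$. The region $|z|>1/\varepsilon$ contributes $O(\varepsilon)$, since there the integrand is at most $C\overline{|\psi|}/z^2$. In between, the integrand converges uniformly and has bounded support.

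**Claim 2:** *$T'\in L^2(\mathbb R)$.*

Claim 1, (2.2), and (2.3) give $|B(T,\psi)|\le C\int(ST)^2|\psi|$. Since the Hilbert transform is bounded, $ST\in L^{2q}$ thus implies $T'\in L^q$ for $1<q<\infty$. In that case, for $\tilde q>q$,
$$\|T(\cdot+z)-T\|_{2\tilde q}\le C|z|^{1/(2\tilde q)}\min(1,|z|^{1-1/q}).$$
By Minkowski's inequality, $ST\in L^{2\tilde q}$ whenever $1-1/\tilde q<2(1-1/q)$. Starting at $q=\min(r,2)$, we reach $q=2$ in finitely many steps.

**Claim 3:** *If the $w_\varepsilon$ are supported in a fixed interval and $\|w_\varepsilon\|_{H^2}=O(\varepsilon)$, then $\mathcal E(\Gamma+w_\varepsilon)=\mathcal E(\Gamma)+o(\varepsilon)$.*

Let $T+h$ be the tangent of the arc length parametrization of $\Gamma+w_\varepsilon$. The change of parameter is $O(\varepsilon)$-close to the identity in $C^1$. So Claim 2 gives $\|h\|_2=O(\varepsilon)$ and $\|h'\|_2=o(1)$. By interpolation, $[h]^2+\|h\|_\infty^2=o(\varepsilon)$. Since $h=Ph-\frac12|h|^2T$, Claim 1 and (2.7) give
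$$\mathcal E_0(T+h)-\mathcal E_0(T)=-\tfrac12D\mathcal E_0(T)(|h|^2T)+O([h]^2)=o(\varepsilon).$$

By Claim 3 and (F2), the functional $\ell$ of $\tilde\eta$ annihilates every smooth field of mean zero that vanishes near the point $\Psi(\infty)$. Logarithmic cutoffs approximate any smooth field of mean zero by such fields, almost everywhere and boundedly in $H^{1/2}\cap L^\infty$. The remark after (2.5) and (F3) finish the proof. ∎

## 7 Mirror symmetry

*Proof of Theorem 1.4.* Let $\gamma$ be a mirror-symmetric critical knot. Being embedded, it meets the mirror only at $x=0$ and $x=\frac12$, and it does so orthogonally.

Invert at $\gamma(\frac12)$, translate, and parametrize by arc length. With a suitable orientation, we obtain a smooth bi-Lipschitz curve $\Gamma\colon\mathbb R\to\mathbb R^3$ of bounded curvature with
$$\Gamma(-x)=\mathsf R\Gamma(x),\qquad\Gamma(0)=0,\qquad\Gamma_3(x)>0\ \text{ for }x>0 .$$
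Its tangent $T$ equals $e_3$ at $0$ and tends to $e_3$ at $\pm\infty$. Hence $x/C\le\Gamma_3(x)\le x$ for $x>0$. We have to show that $\Gamma$ is a line.

**Step 1: Balance of forces.** Differentiation under the integral shows that the first variation of $\Gamma$ is given by (2.5) on $\mathbb R$. By (F2), it vanishes on all $\phi\in C_c^\infty$ with $\int\phi=0$. So $\ell(\phi)=c\cdot\int\phi$ for some $c\in\mathbb R^3$.

For scalar $a\in C_c^\infty$, Fubini's theorem gives $\ell(aT)=\int a\lambda$, where
$$\lambda(\xi)=2\int_{\mathbb R}E(\xi,y)\,dy+4\iint_{x<\xi<y}\Big(\frac1{(y-x)^3}-\frac{T(\xi)\cdot(\Gamma(y)-\Gamma(x))}{|\Gamma(y)-\Gamma(x)|^4}\Big)dx\,dy .$$
The last integrand equals $z^{-3}(1-T(\xi)\cdot\bar T/|\bar T|^4)$. Both $1-T(\xi)\cdot\bar T$ and $1-|\bar T|^2$ are $O(z^2)$. So the integrand is bounded by $C\min(z^{-1},z^{-3})$, and likewise $E\le C\min(1,z^{-2})$.

By dominated convergence, $\lambda$ is continuous and tends to zero at infinity. Since $\lambda=c\cdot T$, this forces $c\cdot e_3=0$. Thus $\lambda(0)=0$.

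**Step 2: Completing the square.** On the upper half-space, define
$$k(X,Y)=\frac{X_3+Y_3}{|X-\mathsf RY|^4}.\qquad\text{Then}\qquad\int_0^\infty k(X,ye_3)\,dy=\frac1{2|X|^2}.$$
For $x,y>0$ put $k_{11}=k(\Gamma(x),\Gamma(y))$, $k_{10}=k(\Gamma(x),ye_3)$, $k_{01}=k(xe_3,\Gamma(y))$, and $k_{00}=k(xe_3,ye_3)$.

All differences $k_{ij}-k_{00}$ are integrable over $(0,\infty)^2$. For $k_{11}$ this was shown in Step 1. For $k_{10}$ and $k_{01}$, apply the same bound to the bi-Lipschitz $C^{1,1}$-curve formed by the negative $e_3$-axis and the upper half of $\Gamma$. By symmetry,
$$\int_{\mathbb R}E(0,y)\,dy=2\int_0^\infty\Big(\frac1{|\Gamma(x)|^2}-\frac1{x^2}\Big)dx=4\iint_{(0,\infty)^2}(k_{10}-k_{00}).$$
The double integral in $\lambda(0)$ is that of $k_{00}-k_{11}$. Therefore
$$0=\lambda(0)=-4\iint_{(0,\infty)^2}(k_{11}-k_{10}-k_{01}+k_{00}).\tag{7.1}$$

**Step 3: Positivity.** For $\xi\in\mathbb R^3$ let $\chi_\xi(X)=\exp(-|\xi|X_3+i\xi_1X_1+i\xi_2X_2)$. The Fourier representation of the Poisson kernel of the four-dimensional half-space gives
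$$k(X,Y)=\frac1{8\pi}\int_{\mathbb R^3}\chi_\xi(X)\,\chi_{-\xi}(Y)\,d\xi .$$
So the integral in (7.1), restricted to $[\varepsilon,1/\varepsilon]^2$, equals
$$\frac1{8\pi}\int_{\mathbb R^3}\Big|\int_\varepsilon^{1/\varepsilon}\big(\chi_\xi(\Gamma(x))-e^{-|\xi|x}\big)\,dx\Big|^2d\xi .$$
By Fatou's lemma, $\int_0^\infty(\chi_\xi(\Gamma(x))-e^{-|\xi|x})\,dx=0$ for almost every $\xi$. By continuity this holds for all $\xi\ne0$. For $\xi=e_3$ it reads
$$\int_0^\infty\big(e^{-\Gamma_3(x)}-e^{-x}\big)\,dx=0 .$$
Since $\Gamma_3(x)\le x$, we conclude that $\Gamma_3(x)=x$. So $\Gamma$ is a line, and $\gamma$ is a round circle.

**Step 4: The flows.** The map $\gamma\mapsto\mathsf R\gamma(-\,\cdot)$ preserves $\mathcal E$, $G$, and $\mathcal M$. By uniqueness, both flows preserve mirror symmetry. Let $\gamma_0$ be symmetric and knotted, and let $t_k\to\infty$. Since $\int_0^\infty n^2<\infty$, there are $t_k'\in[t_k,t_k+1]$ with $n(t_k')\to0$.

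If $K(t_k)$ were bounded, then $K(t_k')$ would be bounded by (4.1). By $(*)$, a subsequence of $\hat\gamma_{t_k'}$ would converge in $C^1$ to a symmetric critical knot of nontrivial type. This is impossible, so $K(t)\to\infty$.

For the free flow, (3.1), (2.6), and Lemma 5.2 show that every uniform limit point of $\hat\gamma_{t_k'}$ is a critical knot. It is symmetric, hence a round circle. Finally, $\|\hat\gamma_{t_k}-\hat\gamma_{t_k'}\|_\infty\to0$ by (4.3). ∎

## A Auxiliaries

**Lemma A.1 (Interpolation).** *We have $\|Sf\|_{2r}^2\le C[f]\,[f]_{\sigma,p}$. Moreover, for each $\varepsilon>0$ and each energy bound there is $\delta>0$ with the following property: a normalized curve in $\mathcal C$ with $\Sigma\ge\varepsilon K$ has an arc of length $K^{-1/\alpha}$ on which $o_\tau\ge\delta$.*

*Proof.* Let $\Delta_zf=f(\cdot+z)-f$. The embeddings into Nikol'skiĭ spaces give
$$\|\Delta_zf\|_q\le C[f]\,|z|^{1/q}\quad(2\le q<\infty),\qquad\|\Delta_zf\|_p\le C[f]_{\sigma,p}|z|^\sigma .$$
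Define $q$ by $\frac1{2r}=\frac{1-\theta}q+\frac\theta p$. For $\theta=\frac12$ this gives $\frac1q=1-\sigma\in(0,\frac12)$. So we can fix $\theta>\frac12$ with $2\le q<\infty$. With $\varsigma=|z|^\alpha[f]_{\sigma,p}/[f]$, Hölder's inequality gives
$$\|\Delta_zf\|_{2r}\le C[f]\,|z|^{1/(2r)}\min(1,\varsigma^\theta).$$
By Minkowski's inequality,
$$\|Sf\|_{2r}^2\le\int\|\Delta_zf\|_{2r}^2\frac{dz}{z^2}\le C[f]\,[f]_{\sigma,p}\int_0^\infty\min(1,\varsigma^{2\theta})\frac{d\varsigma}{\varsigma^2},$$
and the last integral is finite.

For $f=\tau$, let $\rho=K^{-1/\alpha}$ and $a=\sup_{|z|\le\rho}\|\Delta_z\tau\|_\infty$. We have the additional bound
$$\|\Delta_z\tau\|_{2r}^2\le\|\Delta_z\tau\|_\infty^{2\alpha}\|\Delta_z\tau\|_2^{2/r}\le C\big((1+|z|/\rho)\,a\big)^{2\alpha}|z|^{1/r}.$$
Therefore
$$\Sigma\le CK\int_0^\infty\min\Big(1,\ \varsigma^{2\theta},\ \big((1+\varsigma^{1/\alpha})\,a\big)^{2\alpha}\Big)\frac{d\varsigma}{\varsigma^2}.$$
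The integral tends to zero with $a$. So $\Sigma\ge\varepsilon K$ bounds $a$ from below. Since $|\Delta_z\tau|\le C(|z|/\rho)^\alpha$, it also bounds $o_\tau$ from below on some arc of length $\rho$. ∎

**Lemma A.2 (Logarithmic estimates).**

(i) *If $\int v=0$ and $0<\delta\le1$, then $\|v\|_\infty\le C[v]\sqrt{\log(2/\delta)}+C\delta^\alpha[v]_{\sigma,p}$.*

(ii) *For $2\le q<\infty$ we have $\|f\|_q\le C\sqrt q\,\|f\|_{H^{1/2}}$.*

(iii) *For a normalized curve in $\mathcal C$ and $q\ge2/\alpha$ we have $\|\phi\,S\tau\|_2\le CK^{1/(\alpha q)}\|\phi\|_q$.*

*Proof.* Part (i) is the inequality of [BG]. The moving average of $v$ over arcs of length $\delta$ differs from $v$ by at most $C\delta^\alpha[v]_{\sigma,p}$. It is bounded by $\sum_{k\ne0}|\hat v_k|\min(1,1/(\delta|k|))$, where $\hat v_k$ are the Fourier coefficients. Now apply the Cauchy–Schwarz inequality.

Part (ii) follows from the inequalities of Hausdorff–Young and Hölder. For (iii), use Hölder's inequality and interpolate between $\|S\tau\|_2\le C$ and $\|S\tau\|_{2r}\le C\sqrt K$. ∎

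**Lemma A.3 (Three-term commutator).** *Let $\mathcal H(f,g)=\Lambda(fg)-f\Lambda g-(\Lambda f)g$, and let $1-s<s'<\frac12$. Then*
$$\|\mathcal H(f,g)\|_2^2\le C\|f\|_*[f]\,\|g\|_*[g]\le C[f]^2[g]^2,$$
$$\|\mathcal H(f,g)\|_2\le C\|f\|_{H^{s'}}\|g\|_{H^s},\qquad\|\mathcal H(f,g)\|_1\le C\|f\|_{H^{1/4}}\|g\|_{H^{1/4}} .$$

*Proof.* The singular integral formula for $\Lambda$ gives
$$|\mathcal H(f,g)|\le C\int_{\mathbb R}|\Delta_zf|\,|\Delta_zg|\,|z|^{-3/2}\,dz .$$
The last bound follows by the Cauchy–Schwarz inequality. The one before it follows from Minkowski's inequality and $H^s\subset C^{s-1/2}$.

For the first bound, fix $x$ and $R>0$, and let $f_R$ be the mean of $f$ over $[x-R,x+R]$. Then $|f(x)-f_R|^2\le CR\,Sf(x)^2$. Summing over dyadic shells gives
$$\int_{|z|>R}|f(x+z)-f_R|^2|z|^{-3/2}\,dz\le CR^{-1/2}\|f\|_*^2 .$$
Hence
$$\int_{\mathbb R}|\Delta_zf(x)|^2|z|^{-3/2}\,dz\le CR^{1/2}Sf(x)^2+CR^{-1/2}\|f\|_*^2 .$$
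Optimizing in $R$ bounds the left side by $C\|f\|_*Sf(x)$. Thus $|\mathcal H(f,g)|^2\le C\|f\|_*\|g\|_*\,Sf\,Sg$ pointwise. Integrate, and use $\|f\|_*\le[f]$. ∎
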